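\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\T{{\bf T}}
\def\A{{\mathcal A}}
\def\Op{\mathrm{Op}}
\def\vol{\mathrm{vol}}
\def\Fix{\mathrm{Fix}}
\def\eps{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{\bf\small THE HIGHER-DIMENSIONAL TORUS WITHOUT HECKE OPERATORS:\\
SCARS, NONLINEAR MAPS AND THE SHARP CONSTANT ONE HALF}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every hyperbolic $A\in Sp(2n,\Z)$ with irreducible characteristic polynomial has strongly scarred eigenvectors, for a suitable sequence of invariant polarizations asymptotic to the standard one. After a perturbation that is smaller than every power of the Planck constant, every eigenbasis contains such vectors. Conversely, if $n\ge2$ and $A$ has a dominant eigenvalue, then at least half of every quantum limit is Lebesgue measure. The constant $1/2$ is optimal in every dimension. The bound survives, up to an arbitrarily small error, for all nonlinear symplectic maps close to $A$.
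\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Berry--Hannay model}
A matrix $A\in Sp(2n,\Z)$ acts on the torus $\T=\R^{2n}/\Z^{2n}$ and preserves its symplectic form $\omega$. The model introduced by Hannay and Berry \cite{HB} attaches to the integral form $N\omega$ a Hilbert space of dimension $N^n$ and a unitary operator quantizing $A$. Any other integral symplectic form preserved by $A$ can be used in the same way. We call such a form a {\it polarization}. A sequence of polarizations $N(\omega+o(1))$ has the same classical limit as the sequence $N\omega$.

\subsection{Quantum chaos}
A {\it quantum limit} is a limit of phase space distributions of eigenvectors. For ergodic $A$ most eigenvectors converge to Lebesgue measure \cite{BD}, and the basic problem is to determine what the other eigenvectors can do.

For $n=1$, Faure, Nonnenmacher and De Bi\`evre \cite{FND} found quantum limits with an atom of mass $1/2$. Building on \cite{BoD}, Faure and Nonnenmacher \cite{FN} proved that atoms cannot carry more, both for $n=1$ and for a class of matrices in higher dimension.

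\subsection{Hecke quantum unique ergodicity}
Kurlberg and Rudnick \cite{KR} showed that for $n=1$ one obtains equidistribution by passing to eigenvectors of the Hecke operators. In higher dimension this was proved by Gurevich and Hadani \cite{GH}, for prime $N$ and irreducible characteristic polynomial, with the rate $N^{-n/2}$. Kelmer \cite{K1} showed that invariant rational isotropic subspaces are the obstruction. He used them to construct scars, also for certain nonlinear maps \cite{K2}.

Much less is known about arbitrary eigenvectors when $n\ge2$. Their limits satisfy an entropy bound \cite{R2}. Under irreducibility assumptions the limits have full support \cite{DJ,Ki}, and equidistribution holds along a set of $N$ of density one \cite{KORS}. All three results concern linear maps.

\subsection{Motivation}
The question behind \cite{GH} is whether the quantized map is itself ergodic, before any averaging over the Hecke group. Two concrete forms of this question were raised in \cite{FN}.

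The first is whether the bound $1/2$ is sharp in higher dimension. The construction of \cite{FND} needs quantum periods of size $O(\log N)$. For a typical matrix with $n\ge2$, the polarizations $N\omega$ have no such periods \cite{CRZ}.

The second, posed there for $n=1$, is to carry the bound over to nonlinear perturbations of $A$. For these the Ehrenfest time depends on the orbit.

\subsection{Results}
We prove the following. Precise statements are in Section \ref{statements}.
\begin{itemize}
\item {\it Scars.} Every hyperbolic $A$ with irreducible characteristic polynomial has polarizations $N(\omega+o(1))$ along which a quantum limit has atoms. Their total mass is at least $\bar\chi/2\chi_1$, where $\bar\chi$ is the mean and $\chi_1$ the largest of the positive Lyapunov exponents. After a Hamiltonian perturbation of size $O(N^{-\infty})$, no eigenbasis avoids these scars.
\item {\it The sharp bound.} Let $n\ge2$ and let $A$ satisfy the hypotheses of \cite{DJ}. Then every quantum limit dominates half of Lebesgue measure. This holds for all polarizations $N(\omega+o(1))$ and all nonlinear perturbations tending to zero, however slowly. The constant $1/2$ is optimal for each $n\ge2$.
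\item {\it Open sets of nonlinear maps.} The same inequality holds with an error $\eps$ for every symplectic map in a neighborhood of $A$ that depends on $\eps$.
\end{itemize}

Two things are not proved. For $n\ge2$ our scars use polarizations other than $N\omega$, so quantum unique ergodicity for the sequence $N\omega$ itself remains open. For a fixed nonlinear map we do not remove the error $\eps$.

The scars follow the short period mechanism of \cite{FND}. The new point is that Dirichlet's unit theorem produces short periods in every dimension. That quantum limits can depend on the choice of quantization was observed in \cite{CKS}.

For the lower bound we borrow the use of the fastest direction from \cite{DJ} and the orbit dependent Ehrenfest time from \cite{R1,DJN}. The idea that commutation phases restrict invariant states goes back to \cite{NT}. In place of the fractal uncertainty principle we use classical theorems of Rajchman and Pisot.

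\section{Classical Torus}
Put $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$, so that $A\in Sp(2n,\Z)$ means $AJA^T=J$. We write $e(x)=e^{2\pi ix}$ and $e_m(x)=e(m\cdot x)$ for $m\in\Z^{2n}$. Lebesgue measure on $\T$ is denoted by $\vol$. Throughout the paper the characteristic polynomial of $A$ is irreducible over $\Q$.

\subsection{Linear system}
We call $A$ {\it dominated} if it has an eigenvalue $\lambda$ whose modulus is strictly larger than that of every other eigenvalue. Then $\lambda$ is real and $|\lambda|>1$. An embedding of $\Q(\lambda)$ that fixes $\lambda^q$ sends $\lambda$ to a conjugate of the same modulus, and hence to itself. Therefore
\begin{equation}\label{degree}
\Q(\lambda^q)=\Q(\lambda)\qquad(q\ge1).
\end{equation}
In particular $A^2$ has irreducible characteristic polynomial and is dominated.

For the rest of this section let $A$ be dominated with $\lambda>1$. Choose column vectors $v,v'$ and row vectors $\ell,\ell'$ with
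\[
Av=\lambda v,\quad \ell A=\lambda\ell,\quad Av'=\lambda^{-1}v',\quad \ell'A=\lambda^{-1}\ell',\quad \ell v=\ell'v'=1 .
\]
The vector $J\ell'^T$ is an eigenvector of $A$ with eigenvalue $\lambda$, so it is a nonzero multiple of $v$. The rational vectors orthogonal to $v$ form a proper $A^T$-invariant subspace, which must be zero, and the same holds for $v'$. Thus
\begin{equation}\label{nonzero}
\sigma:=\ell J\ell'^T\ne0,\qquad m\cdot v\ne0,\quad m\cdot v'\ne0\qquad(0\ne m\in\Z^{2n}).
\end{equation}

\subsection{Perturbed system}
Let $F=F_j$ be diffeomorphisms of $\T$ converging to $A$ in $C^\infty$. The symbol $o(1)$ always refers to $j\to\infty$. We measure expansion by the smooth functions
\[
\Lambda_t(x)=\ell\,DF^t(x)\,v,\qquad t\ge0 .
\]

\begin{lemma}\label{dyn}
There is $\kappa<1$ such that the following hold uniformly in $x\in\T$ and $s,t\ge0$.
\begin{enumerate}
\item[(a)] $\Lambda_1=\lambda+o(1)$, and $\Lambda_{s+t}(x)=(1+o(1))\,\Lambda_s(F^tx)\,\Lambda_t(x)$.
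\item[(b)] $DF^t(x)=\Lambda_t(x)\,\big(v\ell+O(\kappa^t)+o(1)\big)$.
\item[(c)] $|D^kF^t(x)|=o(1)\,\Lambda_t(x)^k$ for each fixed $k\ge2$.
\end{enumerate}
The same holds for $F^{-1}$, with $v',\ell'$ in place of $v,\ell$.
\end{lemma}

\begin{proof}
Choose $\kappa<1$ and a norm on $\R^{2n}=\R v\oplus\ker\ell$ such that $\|A\|=\lambda$ and $\|A|_{\ker\ell}\|<\kappa\lambda$. Let $w\in\ker\ell$ with $|w|\le1$. Then
\[
DF(x)(v+w)=(\lambda+o(1))(v+w_1),\qquad w_1\in\ker\ell,\quad |w_1|\le\kappa|w|+o(1).
\]
By iteration, $DF^t(v+w)$ is a positive multiple of $v+w_t$, where $w_t\in\ker\ell$ and $|w_t|\le\kappa^t|w|+o(1)$. The same argument applies to row vectors. In particular
\[
DF^tv=\Lambda_t\,(v+o(1)),\qquad \ell DF^t=\Lambda_t\,(\ell+o(1)).
\]
Multiplying these two formulas gives (a). The second one also shows that the positive multiple above is $\Lambda_t(1+o(1))$, which gives (b).

We prove (c) by induction on $k$. Differentiating $F^{s+1}=F\circ F^s$ gives
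\[
D^kF^{s+1}(x)=DF(F^sx)\,D^kF^s(x)+R_s .
\]
Each term of $R_s$ is a derivative of $F$ of order at least two, applied to derivatives of $F^s$ whose orders are less than $k$ and add up to $k$. So $|R_s|=o(1)\Lambda_s^k$. Solving the recursion and using (a) and (b), we get
\[
|D^kF^t|\le o(1)\sum_{s<t}\Lambda_t\Lambda_s^{k-1}=o(1)\Lambda_t^k .\qedhere
\]
\end{proof}

\section{Quantization of the Torus}

\subsection{The Weyl quantization model}
Let $\Theta$ be a real invertible antisymmetric matrix with $A\Theta A^T=\Theta$. The Rieffel torus $\A_\Theta$ is the universal $C^*$-algebra generated by unitaries $s(m)$, $m\in\Z^{2n}$, subject to
\[
s(m)s(m')=e\big(\tfrac12\,m\cdot\Theta m'\big)\,s(m+m').
\]
For $f\in C^\infty(\T)$ put $\Op(f)=\sum_m\hat f(m)s(m)$. The torus and the matrix $A$ act by the automorphisms
\[
\tau_x\,s(m)=e_m(x)s(m),\qquad \alpha_A\,s(m)=s(A^Tm).
\]
They satisfy $\alpha_A\Op(f)=\Op(f\circ A)$ and $\tau_x\alpha_A=\alpha_A\tau_{Ax}$. The Berry--Hannay model is the case $\Theta=J/N$.

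We shall always have $\Theta=\hbar(J+o(1))$ with $\hbar\to0$. Then $\Theta=BJB^T$ for a matrix $B=\hbar^{1/2}(I+o(1))$. Let $a\mapsto a^w$ be the Weyl quantization on $L^2(\R^n)$, normalized by
\[
e(\xi\cdot y)^w\,e(\xi'\cdot y)^w=e\big(\tfrac12\,\xi\cdot J\xi'\big)\,e((\xi+\xi')\cdot y)^w .
\]
Then $\Op(f)\mapsto(f\circ B)^w$ is a representation of $\A_\Theta$, and it is faithful. Indeed, its kernel is invariant under every $\tau_x$, and the average over $\T$ of a nonzero positive element is a nonzero scalar. So norms and positivity can be tested on $L^2(\R^n)$. We measure symbols at the Planck scale by
\[
\|f\|_k=\max_{|\beta|\le k}\ \hbar^{|\beta|/2}\sup|\partial^\beta f| .
\]

\subsection{Equivariant quantization}\label{equiv}
Polarizations correspond to those $\Theta$ for which $\Theta^{-1}$ is integral. In this case $s(m)$ is central exactly when $m$ lies in the lattice $Z=\Theta^{-1}\Z^{2n}$. By the Stone--von Neumann theorem, an irreducible representation is finite dimensional and is determined by its central character. Two central characters differ by a character of $Z$, and such a character extends to $\Z^{2n}$. Hence $\T$ acts transitively on the irreducible representations.

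Let $\pi_0$ be one of them. Then $\pi_0\alpha_A\simeq\pi_0\tau_y$ for some $y$. Since $\det(A-I)\ne0$, we can solve $x=Ax+y$. The representation $\pi=\pi_0\tau_x$ is then fixed by $A$. This means that there is a unitary $U_0$ with
\[
U_0^{-1}\pi(X)U_0=\pi(\alpha_AX),\qquad X\in\A_\Theta .
\]

\subsection{Quantum mechanical system}
Let $H=(H_t)_{0\le t\le1}$ be a piecewise continuous family of real functions in $C^\infty(\T)$. Let $\phi_t$ be the flow of the vector field $\hbar^{-1}\Theta\nabla H_t$. Define unitaries $W_t\in\A_\Theta$ by
\[
\dot W_t=\frac{2\pi i}{\hbar}\Op(H_t)W_t,\qquad W_0=1 .
\]
The classical and the quantum systems are
\[
F=A\circ\phi_1,\qquad \alpha(X)=W_1^*\,\alpha_A(X)\,W_1 .
\]
For a polarization, $\alpha$ is implemented by $U=U_0\pi(W_1)$. Every unit eigenvector $\psi$ of $U$ gives an $\alpha$-invariant state $X\mapsto\langle\pi(X)\psi,\psi\rangle$.

Take $\Theta=J/N$ and $\hbar=1/N$. Every symplectic diffeomorphism $C^\infty$-close to $A$ is then of the form $A\circ\phi_1$ with $H$ small, after conjugation by a small translation. The translation is chosen to cancel the flux, which is possible because $A-I$ is invertible (cf.\ \cite{MS}).

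\section{Quantum Ergodicity without Hecke Operators}\label{statements}
A {\it semiclassical sequence} for $A$ is a sequence $(\hbar_j,\Theta_j,H_j)$ such that
\[
\hbar_j\to0,\qquad \Theta_j/\hbar_j\to J,\qquad \sup_t\|H_{j,t}\|_{C^r}\to0\ \text{ for every } r .
\]
No relation between the three rates is assumed. A measure $\mu$ is a {\it quantum limit} if there are $\alpha_j$-invariant states $\varphi_j$ such that, along a subsequence,
\[
\varphi_j(\Op(f))\longrightarrow\int_\T f\,d\mu\qquad\text{for all } f\in C^\infty(\T).
\]

For hyperbolic $A$, let $\chi_1\ge\dots\ge\chi_n>0$ be the logarithms of the moduli of the expanding eigenvalues, and let $\bar\chi$ be their mean. Let $\Fix(A)$ be the finite set of fixed points of $A$ on $\T$.

\begin{theorem}[Scars]\label{scars}
Let $A\in Sp(2n,\Z)$ be hyperbolic, with irreducible characteristic polynomial. There are polarizations $\Theta_j=\hbar_j(J+o(1))$, $\hbar_j\to0$, with the following properties.
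\begin{enumerate}
\item[(a)] Some sequence of eigenvectors of $U_0$ has a quantum limit $\mu$ with
\begin{equation}\label{weight}
\mu(\Fix(A))\ge\frac{\bar\chi}{2\chi_1}.
\end{equation}
\item[(b)] There are Hamiltonians $H_j=O(\hbar_j^\infty)$ in $C^\infty(\T)$ such that, for every choice of orthonormal eigenbases of the operators $U$, some sequence of basis vectors has a quantum limit satisfying \eqref{weight}.
\end{enumerate}
\end{theorem}

\begin{theorem}[The sharp bound]\label{half}
Let $n\ge2$, and let $A\in Sp(2n,\Z)$ be dominated, with irreducible characteristic polynomial. Every quantum limit $\mu$ of every semiclassical sequence for $A$ satisfies
\begin{equation}\label{main}
\mu\ge\tfrac12\vol .
\end{equation}
For each $n\ge2$ this statement becomes false if $\frac12$ is replaced by a larger constant.
\end{theorem}

Since $H_j$ may tend to zero as slowly as we like, Theorem \ref{half} also applies to fixed nonlinear maps. Write $D^\eps$ for the $\eps$-neighborhood of a set $D\subset\T$.

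\begin{corollary}[Nonlinear maps]\label{open}
Let $A$ be as in Theorem \ref{half} and let $\eps>0$. There are $r$ and $\delta>0$ with the following property. Fix $H$ with $\sup_t\|H_t\|_{C^r}\le\delta$, and quantize $F=A\circ\phi_1$ with $\Theta=J/N$. Then every limit $\mu$ of eigenvectors of $U$, as $N\to\infty$, satisfies
\[
\mu(D^\eps)\ge\tfrac12\vol(D)-\eps\qquad\text{for every Borel set } D\subset\T .
\]
\end{corollary}

\begin{proof}
Otherwise there are $H_j\to0$ and corresponding limits $\mu_j$ that violate the inequality. We may assume that $\mu_j\to\mu$ weakly. For each $j$ choose an eigenvector at a level $N_j\ge j$ whose state $\varphi_j$ satisfies $|\varphi_j(s(m))-\int e_m\,d\mu_j|\le1/j$ for $|m|\le j$. Then $\mu$ is a quantum limit of a semiclassical sequence, so $\mu\ge\frac12\vol$. For large $j$ the L\'evy--Prokhorov distance from $\mu_j$ to $\mu$ is less than $\eps$. This gives $\mu_j(D^\eps)\ge\mu(D)-\eps$ for all $D$, a contradiction.
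\end{proof}

We prove \eqref{main} in Section \ref{lower}. Theorem \ref{scars} and the optimality of $\frac12$ are proved in Section \ref{construct}. From now on we mostly drop the index $j$.

\section{Proof of the Lower Bound}\label{lower}
The proof has three stages. The first collects two facts about Weyl operators. In the second we move an observable forward and backward in time until it oscillates at the Planck scale. This reduces \eqref{main} to an inequality for one pair of conjugate operators. The third stage proves that inequality by arithmetic means.

\subsection{Preparation stage}
Let $a_j$ be functions on $\R^{2n}$, each of whose derivatives is bounded uniformly in $j$. A {\it local limit} of $(a_j)$ is a locally uniform limit, along a subsequence, of translates $a_j(y_j+\cdot)$. Part (b) below is an instance of the method of limit operators \cite{RRS}. Put $k_0=2n+2$.

\begin{lemma}\label{weyl}
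\begin{enumerate}
\item[(a)] $\|a^w\|\le C\|a\|_{C^{k_0}}$. Hence $\|\Op(f)\|\le C\|f\|_{k_0}$.
\item[(b)] If the $a_j$ are real and $a^w\ge0$ for every local limit $a$, then $a_j^w\ge-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B:L^2(\R^n)\to L^2(\R^{2n})$ be the isometry given by Gaussian coherent states. Up to a factor of constant modulus that does not depend on $a$, the kernel $K_a(y,y')$ of $\mathcal Ba^w\mathcal B^*$ is
\[
\int a\Big(\frac{y+y'}2+w\Big)\,e^{-2\pi|w|^2}\,e\big(\pm w\cdot J(y-y')\big)\,dw ,
\]
with a sign fixed by convention. Integration by parts gives
\[
|K_a(y,y')|\le C\|a\|_{C^{k_0}}(1+|y-y'|)^{-k_0},
\]
and (a) follows from Schur's test.

For (b), fix a real smooth function $\rho$, supported in the unit ball, with $\int\rho^2=1$. Put $\rho_u(y)=R^{-n}\rho((y-u)/R)$. Then $\int\rho_u(y)\rho_u(y')\,du=1+O(|y-y'|/R)$. For a unit vector $\psi$ and $\Psi=\mathcal B\psi$, Schur's test gives
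\[
\langle a_j^w\psi,\psi\rangle=\int\langle K_{a_j}\rho_u\Psi,\rho_u\Psi\rangle\,du+O(1/R),\qquad \int\|\rho_u\Psi\|^2du=1 .
\]
Suppose that the left side is at most $-2\delta<0$ for suitable $\psi$ and infinitely many $j$. Fix $R$ large. For these $j$ there is a point $y_j$ and a unit vector $\Psi_j$, supported in the ball $|y-y_j|\le R$, with $\langle K_{a_j}\Psi_j,\Psi_j\rangle\le-\delta$. Pass to a local limit $a$ of $a_j(y_j+\cdot)$. On the square of that ball, $K_{a_j}-K_{a(\cdot-y_j)}$ tends to zero uniformly. The second kernel defines a positive operator, so we have a contradiction.
\end{proof}

For a fixed smooth $f\ge0$, the local limits of $f\circ B$ are nonnegative constants. Therefore
\begin{equation}\label{garding}
\Op(f)\ge-o(1).
\end{equation}
In particular every sequence of states has a subsequence that converges to a probability measure.

\begin{lemma}[Egorov estimate]\label{egorov}
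Along a semiclassical sequence,
\[
\|\alpha(\Op(f))-\Op(f\circ F)\|\le C\hbar^{1/2}\|f\|_{k_0+3},
\]
with $C$ independent of $j$ and of $f\in C^\infty(\T)$.
\end{lemma}

\begin{proof}
The defining relations give
\[
[s(m),\Op(f)]=\Op\Big(e_m\,\big(f(\cdot-\tfrac12\Theta m)-f(\cdot+\tfrac12\Theta m)\big)\Big).
\]
The quadratic terms cancel in Taylor's formula. So the difference in brackets equals $-\Theta m\cdot\nabla f+r_m$, where $\|r_m\|_{k_0}\le C\hbar^{3/2}|m|^3\|f\|_{k_0+3}$. We sum against the rapidly decaying Fourier coefficients of $H_t$ and use Lemma \ref{weyl}(a). This gives
\[
-\frac{2\pi i}{\hbar}[\Op(H_t),\Op(f)]=\Op\big(\hbar^{-1}\Theta\nabla H_t\cdot\nabla f\big)+O\big(\hbar^{1/2}\|f\|_{k_0+3}\big).
\]
Apply this to $f_t=f\circ A\circ\phi_1\circ\phi_t^{-1}$, which satisfies $\|f_t\|_{k_0+3}\le C\|f\|_{k_0+3}$. It shows that the derivative of $W_t^*\Op(f_t)W_t$ is $O(\hbar^{1/2}\|f\|_{k_0+3})$. Now integrate over $[0,1]$.
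\end{proof}

Since $F\to A$, it follows that quantum limits are $A$-invariant.

\subsection{Passage to the Planck scale}
Let $A$ be as in Theorem \ref{half}, and let $\varphi=\varphi_j$ be invariant states converging to $\mu$.

\step1 We may assume $\lambda>1$. Indeed, $\alpha^2$ is the system attached to $A^2$ and to the concatenation of $H$ with $H\circ A$, and $\varphi$ is $\alpha^2$-invariant.

\step2 {\it Stopping the observable.} Fix a smooth nondecreasing function $G$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For a fixed $f\in C^\infty(\T)$ define
\[
g_t=G(\hbar^{1/2}\Lambda_t),\qquad p_t=g_t-g_{t-1}\circ F,\qquad f^+=\sum_{t\ge1}p_t\cdot(f\circ F^t).
\]
Define $f^-$ in the same way, using $F^{-1},v',\ell'$. By Lemma \ref{dyn}(a), for large $j$,
\begin{equation}\label{support}
1\le\hbar^{1/2}\Lambda_t\le3\lambda\qquad\text{on the support of } p_t .
\end{equation}
So at each point only boundedly many terms of $f^+$ are nonzero. By Lemma \ref{dyn}(b) and (c), each norm $\|f^+\|_k$ is bounded uniformly in $j$. The same holds for $f^-$.

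Let $t_*$ be the first time at which $\hbar^{1/2}\Lambda_t\ge3\lambda$ on all of $\T$. Then $\lambda^{t_*}=\hbar^{-1/2+o(1)}$, and $p_t=0$ for $t>t_*$. The weights were chosen so that the following sum telescopes:
\begin{equation}\label{telescope}
\sum_{t=1}^{t_*}p_t\circ F^{-t}=g_{t_*}\circ F^{-t_*}-g_0=1 .
\end{equation}

\step3 {\it The expectation is unchanged.} We claim that
\begin{equation}\label{marginal}
\varphi(\Op(f^\pm))\longrightarrow\int f\,d\mu .
\end{equation}
We treat $f^+$, since the other case is identical. For $0\le r\le t\le t_*$ and $t\ge1$ put
\[
b_{t,r}=(p_t\circ F^{-r})\cdot(f\circ F^{t-r}).
\]
Fix $k$. By Lemma \ref{dyn}, if $|i|\le t_*$ and $u$ ranges over a bounded subset of $C^\infty(\T)$, then $\|u\circ F^i\|_k\le\hbar^{-o(1)}$. Moreover
\[
\Lambda_t\circ F^{-r}=\ell\,(DF\circ F^{t-1-r})\cdots(DF\circ F^{-r})\,v ,
\]
and each factor has norm at most $\lambda+o(1)$. A derivative of order $k$ of this product has at most $t^k$ terms, and in each of them at most $k$ factors are differentiated. Hence
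\[
\|\hbar^{1/2}\Lambda_t\circ F^{-r}\|_k\le\hbar^{1/2}\,t^k\,(\lambda+o(1))^t\,\hbar^{-o(1)}\le\hbar^{-o(1)} .
\]
The same bound holds for $\hbar^{1/2}\Lambda_{t-1}\circ F^{1-r}$. Thus $\|b_{t,r}\|_k\le\hbar^{-o(1)}$.

We have $b_{t,r}\circ F=b_{t,r-1}$. Lemma \ref{egorov} and the invariance of $\varphi$ therefore give
\[
|\varphi(\Op(b_{t,r}))-\varphi(\Op(b_{t,r-1}))|\le\hbar^{1/2-o(1)} .
\]
Sum this over the $O(\log^2\hbar)$ pairs $(t,r)$. By definition $\sum_tb_{t,0}=f^+$, and $\sum_tb_{t,t}=f$ by \eqref{telescope}. This proves \eqref{marginal}.

\step4 {\it Local limits.} Let $x_j\in\T$ be arbitrary. Let $t=t_j$ be the least integer with $\hbar^{1/2}\Lambda_t(x_j)\ge1$, so that $t\to\infty$. Along a subsequence,
\[
\hbar^{1/2}\Lambda_t(x_j)\to a\in[1,\lambda],\qquad F^t(x_j)\to z\in\T .
\]
By Lemma \ref{dyn}(c) the gradient of $1/\Lambda_t$ is $o(1)$ everywhere. Hence $\hbar^{1/2}\Lambda_t(x_j+By)\to a$, locally uniformly in $y$. By Lemma \ref{dyn}(b), the differential of $y\mapsto F^t(x_j+By)$ tends to $a\,v\ell$. So
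\[
F^t(x_j+By)\longrightarrow z+a(\ell y)v .
\]
By Lemma \ref{dyn}(a), for each fixed $k\in\Z$ we have
\[
p_{t+k}(x_j+By)\longrightarrow q_k:=G(a\lambda^k)-G(a\lambda^{k-1}).
\]
The numbers $q_k$ are nonnegative and add up to $1$. By \eqref{support}, only the indices $|k|\le k_1$ contribute, where $k_1$ depends on $\lambda$ alone.

The same argument applies to $f^-$. We conclude that every local limit of $(f^++f^-)\circ B$ has the form
\begin{equation}\label{limit}
y\longmapsto\sum_{|k|\le k_1}q_k\,(f\circ A^k)\big(z+a(\ell y)v\big)+\sum_{|k|\le k_1}q'_k\,(f\circ A^{-k})\big(z'+a'(\ell'y)v'\big).
\end{equation}
Here $a,a'\in[1,\lambda]$, and $(q_k)$ and $(q'_k)$ are probability vectors.

\subsection{The uncertainty statement}
Let $Q$ and $Q'$ be the Weyl quantizations of the linear forms $\ell y$ and $\ell'y$. They satisfy
\[
e(rQ)\,e(r'Q')=e(\sigma rr')\,e(r'Q')\,e(rQ),
\]
and $\sigma\ne0$ by \eqref{nonzero}. The quantization of \eqref{limit} is a function of $Q$ plus a function of $Q'$. For $f\in C^\infty(\T)$ write $f_L=\frac1L\sum_{i=0}^{L-1}f\circ A^i$.

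\begin{lemma}[Uncertainty Lemma]\label{uncertainty}
Let $f\ge0$ be smooth and let $\eps>0$. For all sufficiently large $L$, all $z,z'\in\T$ and all $a,a'\in[1,\lambda]$,
\[
f_L(z+aQv)+f_L(z'+a'Q'v')\ \ge\ \int f\,d\vol-\eps
\]
as operators on $L^2(\R^n)$.
\end{lemma}

The lemma implies \eqref{main}. Indeed, take $L$ so large that it applies and that $|f_L\circ A^k-f_L|\le\eps$ for $|k|\le k_1$. Apply Step 4 to the function $f_L$. The quantization of every local limit of $((f_L)^++(f_L)^-)\circ B$ is then at least $\int f\,d\vol-3\eps$. Lemma \ref{weyl}(b) gives
\[
\Op\big((f_L)^++(f_L)^-\big)\ge\int f\,d\vol-3\eps-o(1).
\]
Apply $\varphi$ to both sides. By \eqref{marginal} and the $A$-invariance of $\mu$, the left side tends to $2\int f\,d\mu$. Since $f\ge0$ and $\eps>0$ are arbitrary, \eqref{main} follows.

\subsection{Proof of the Uncertainty Lemma}

\step1 {\it An arithmetic fact.} A {\it transform} will mean the sequence of Fourier coefficients of a complex measure on the circle. The averages $\frac1R\sum_{i=0}^{R-1}u(k+i)$ of a transform $u$ converge as $R\to\infty$, uniformly in $k$, to a constant. We call it the mean of $u$. Write $\|x\|_{\R/\Z}$ for the distance from $x$ to $\Z$. We use two classical theorems.

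\begin{itemize}
\item {\it Rajchman's theorem} (see \cite{dLK}). A transform that tends to $0$ as $k\to-\infty$ also tends to $0$ as $k\to+\infty$.
\item {\it Pisot's theorem} (\cite{C}, Chapter VIII). Let $\lambda>1$ be algebraic, and suppose that $\|\gamma\lambda^k\|_{\R/\Z}\to0$ as $k\to+\infty$ for some real $\gamma\ne0$. Then every other conjugate of $\lambda$ has modulus less than $1$.
\end{itemize}

\begin{lemma}\label{arith}
Let $\gamma\ne0$ be real. If $u(k)$ and $u(k)e(\gamma\lambda^k)$ are both transforms, then $u$ has mean zero.
\end{lemma}

\begin{proof}
The transform $u(k)(e(\gamma\lambda^k)-1)$ tends to $0$ as $k\to-\infty$, and hence also as $k\to+\infty$. Suppose that the mean of $u$ is not zero. Then for some $c>0$ the set $\mathcal K=\{k:|u(k)|\ge c\}$ has bounded gaps, and $\|\gamma\lambda^k\|_{\R/\Z}\to0$ as $k\to+\infty$ in $\mathcal K$.

Finitely many translates of $\mathcal K$ cover $\Z$. By van der Waerden's theorem there is $R$ such that every interval $[k,k+R]$ contains a progression
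\[
k+b+iq\in\mathcal K,\qquad 0\le i<2n,\quad q\ge1 .
\]
By \eqref{degree}, the numbers $\lambda^{b+iq}$ form a basis of $\Q(\lambda)$. There are only finitely many pairs $(b,q)$. So there is one integer $D\ge1$ such that, for each pair, $D=\sum_ic_i\lambda^{b+iq}$ with bounded integers $c_i$. Multiplying by $\gamma\lambda^k$, we find that $\|D\gamma\lambda^k\|_{\R/\Z}\to0$ as $k\to+\infty$ through all integers.

The conjugates of $\lambda$ form $n\ge2$ reciprocal pairs, so some conjugate other than $\lambda$ has modulus at least $1$. This contradicts Pisot's theorem.
\end{proof}

\step2 {\it A stationary state.} Suppose that Lemma \ref{uncertainty} fails along a sequence $L\to\infty$, with parameters $z,z',a,a'$ depending on $L$, and let $\psi_L$ be unit vectors on which it fails. The unitaries
\[
X(m)=e_m(z+aQv),\qquad Y(m')=e_{m'}(z'+a'Q'v')
\]
form two representations of $\Z^{2n}$. With $c=\sigma aa'$ they satisfy
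\begin{equation}\label{comm}
X(m)Y(m')=e\big(c\,(m\cdot v)(m'\cdot v')\big)\,Y(m')X(m).
\end{equation}
The substitution $(m,m')\mapsto(A^Tm,A^Tm')$ preserves this relation. So it defines an automorphism of the $*$-algebra with basis $X(m)Y(m')$ and relation \eqref{comm}. Average the vector state of $\psi_L$ over the first $L$ iterates of this automorphism. Then pass to a subsequence along which $c$ and the values of the averaged state on all basis elements converge.

The limit of $c$ is not zero. The structure constants of the algebra are continuous in $c$, so positivity passes to the limit. We obtain an invariant state. Its GNS representation consists of unitaries $X(m),Y(m')$ satisfying \eqref{comm}, a unit vector $\Omega$, and a unitary $\mathcal U$ with
\[
\mathcal U\Omega=\Omega,\qquad \mathcal UX(m)\mathcal U^{-1}=X(A^Tm),\qquad \mathcal UY(m')\mathcal U^{-1}=Y(A^Tm').
\]
The spectral theorem defines $g(X)$ and $g(Y)$ for bounded Borel functions $g$ on $\T$. Let $\nu$ and $\nu'$ be the spectral measures of $X$ and $Y$ in the vector $\Omega$. They are $A$-invariant probability measures, and by construction
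\begin{equation}\label{bad}
\int f\,d\nu+\int f\,d\nu'\le\int f\,d\vol-\eps .
\end{equation}

\step3 {\it The singular parts are orthogonal.} Let $e_m^*(x)$ be the limit of $\frac1L\sum_{i<L}e_m(A^ix)$ where this limit exists, and $0$ elsewhere. Put
\[
\mathcal N=\bigcup_{m\ne0}\{e_m^*\ne0\}.
\]
By Birkhoff's theorem, the restriction of an $A$-invariant measure to $\T\setminus\mathcal N$ has no nonzero Fourier coefficient except at $m=0$. It is therefore a multiple of $\vol$. We claim that
\begin{equation}\label{orth}
1_{\mathcal N}(X)\Omega\ \perp\ 1_{\mathcal N}(Y)\Omega .
\end{equation}

Partition $\mathcal N$ into countably many invariant Borel sets, on each of which some $|e_m^*|$ with $m\ne0$ is bounded below. It is enough to prove that $1_E(X)\Omega\perp1_{E'}(Y)\Omega$ for any two pieces $E,E'$. Write $1_E=g\,e_m^*$ and $1_{E'}=g'e_{m'}^*$, where $m,m'\ne0$ and $g,g'$ are bounded and invariant. The vectors $\xi=g(X)\Omega$ and $\eta=g'(Y)\Omega$ are fixed by $\mathcal U$. Consider the transform
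\[
u(k)=\langle\mathcal U^kX(m)\xi,\,Y(m')\eta\rangle .
\]
The averages of $\mathcal U^kX(m)\xi$ converge to $1_E(X)\Omega$, and those of $\mathcal U^kY(m')\eta$ converge to $1_{E'}(Y)\Omega$. By the mean ergodic theorem, the mean of $u$ is $\langle1_E(X)\Omega,1_{E'}(Y)\Omega\rangle$.

Put $m_k=(A^T)^km$, so that $\mathcal U^kX(m)\xi=X(m_k)\xi$ and $m_k\cdot v=\lambda^k\,m\cdot v$. Put $\gamma=-c\,(m\cdot v)(m'\cdot v')$, which is nonzero by \eqref{nonzero}. Then \eqref{comm} gives
\[
u(k)\,e(\gamma\lambda^k)=\langle X(m_k)Y(-m')\xi,\,\eta\rangle=\langle Y(-m')\xi,\ \mathcal U^kX(-m)\eta\rangle .
\]
The right side is again a transform. By Lemma \ref{arith} the mean of $u$ is zero, which proves \eqref{orth}.

\step4 {\it Conclusion.} Let $\zeta=1_{\mathcal N}(X)\Omega+1_{\mathcal N}(Y)\Omega$. By \eqref{orth},
\[
\|\zeta\|^2=\nu(\mathcal N)+\nu'(\mathcal N)=\langle\zeta,\Omega\rangle\le\|\zeta\| .
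\]
So $\nu(\mathcal N)+\nu'(\mathcal N)\le1$, and hence $\nu+\nu'\ge\vol$. This contradicts \eqref{bad}. The Uncertainty Lemma and \eqref{main} are proved. $\hfill\blacksquare$

\section{Proof of the Scarring Theorem}\label{construct}
Let $A$ be as in Theorem \ref{scars}, and put $w=\bar\chi/2\chi_1$.

\subsection{Polarizations with short periods}

\step1 {\it Choice of the polarization.} The ring $\mathcal O=\Z[A+A^{-1}]$ is an order in a number field of degree $n$. Put $\mathcal O_\R=\R[A+A^{-1}]$. By Dirichlet's unit theorem the group
\[
\mathcal G=\mathcal O_\R^\times\big/\big(\R_{>0}\cdot\mathcal O^\times\big)
\]
is compact.

Let $g$ be the real matrix that equals $A$ on the unstable subspace and $A^{-1}$ on the stable subspace. On each complex eigenspace of $A+A^{-1}$ it acts as a scalar, so $g\in\mathcal O_\R^\times$. The powers of an element of a compact group return arbitrarily close to the identity. Hence there are integers $M=M_j\to\infty$, units $u\in\mathcal O^\times$ and numbers $\hbar>0$ with $\hbar\,u\,g^M\to I$. Define
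\[
S=u\,(A^M+A^{-M})=u\,(g^M+g^{-M}),\qquad \Theta=S^{-1}J .
\]
Every element $S$ of $\mathcal O$ commutes with $A$ and satisfies $SJ=JS^T$. So $\Theta$ is antisymmetric and $A$-invariant, and $\Theta^{-1}$ is integral. Also $\hbar S\to I$, which means $\Theta=\hbar(J+o(1))$. Taking determinants in $\hbar ug^M\to I$ gives
\begin{equation}\label{size}
\log(1/\hbar)=M\bar\chi+o(1).
\end{equation}
Let $\pi$ and $U_0$ be as in Section \ref{equiv}. We omit $\pi$ from the notation. The lattice of central elements is $Z=S^T\Z^{2n}$.

\step2 {\it The period.} We have $A^{2M}+I=u^{-1}A^MS$, so $(A^T)^{2M}m+m\in Z$ for every $m$. Hence
\[
U_0^{-2M}s(m)U_0^{2M}=c(m)\,s(-m)
\]
for some scalars $c(m)$. The left side and $s(-m)$ obey the same multiplication rule, so $c$ is a character. Write $c(m)=e_m(y)$. Conjugating the identity by $U_0$ gives $c(A^Tm)=c(m)$, that is, $y\in\Fix(A)$. Thus
\begin{equation}\label{period}
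U_0^{-2M}\Op(f)U_0^{2M}=\Op(f(y-\cdot)).
\end{equation}
By Schur's lemma $U_0^P$ is a scalar, where $P=4M$.

\subsection{Scarred eigenvectors}

\step3 {\it A localized state.} Fix $0\ne\beta\in C_c^\infty(\R^{2n})$. Let $\mathrm{tr}$ be the normalized trace, and put
\[
b=\sum_m\beta(\hbar^{1/2}m)s(m),\qquad \varphi_0(X)=\frac{\mathrm{tr}(b^*Xb)}{\mathrm{tr}(b^*b)} .
\]
The trace of $s(m)$ vanishes unless $m\in Z$, and the nonzero vectors of $Z$ have length at least $1/2\hbar$. So the operators $s(m)$ with $|m|=O(\hbar^{-1/2})$ are orthonormal for $\mathrm{tr}$, and $\mathrm{tr}(b^*b)\asymp\hbar^{-n}$.

The coefficient of $s(m+m')$ in $s(m)b-b$ is
\[
e\big(\tfrac12m\cdot\Theta m'\big)\beta(\hbar^{1/2}m')-\beta(\hbar^{1/2}(m+m'))=O(\hbar^{1/2}|m|),
\]
and only $O(\hbar^{-n})$ of these coefficients are nonzero. For $|m|\le\hbar^{-1/2}$ the Cauchy--Schwarz inequality now gives
\begin{equation}\label{local}
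\varphi_0(s(m))=1+O(\hbar^{1/2}|m|).
\end{equation}
For larger $m$ this estimate is trivial.

\step4 {\it Averaging over the period.} Let $V\ge0$ be a fixed smooth function that equals $1$ on $\Fix(A)$. Put
\[
\overline V=\frac1P\sum_{t\bmod P}U_0^{-t}\Op(V)U_0^t,\qquad t_0=wM-\sqrt M .
\]
The matrix $A$ is diagonalizable, so $\|A^t\|\le Ce^{\chi_1|t|}$. By \eqref{size}, $\hbar^{1/2}\|A^t\|\to0$ uniformly for $|t|\le t_0$. By \eqref{local} and \eqref{period}, the value of $\varphi_0$ on the $t$-th term of the sum is
\[
V(0)+o(1)\ \text{ if } |t|\le t_0,\qquad V(y)+o(1)\ \text{ if } |t-2M|\le t_0 .
\]
These two windows are disjoint modulo $P$, since $w\le\frac12$. By \eqref{garding} every other term is at least $-o(1)$. Therefore
\begin{equation}\label{top}
\max\operatorname{spec}\overline V\ \ge\ \varphi_0(\overline V)\ \ge\ \frac{4t_0}{4M}-o(1)=w-o(1).
\end{equation}

Now choose bump functions $0\le V_k\le1$ that decrease to the indicator of $\Fix(A)$ and satisfy $\|V_k\|_{C^r}\le C_rk^r$. From here on take $V=V_{k(j)}$, where $k(j)\le1/\hbar$ tends to infinity. If it does so slowly enough, then \eqref{top} still holds, and by \eqref{garding} we have
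\[
\|\Op(V)\|\le2,\qquad \Op(V_k)\ge\Op(V)-o(1)\ \text{ for each fixed } k .
\]
Suppose that unit eigenvectors $\psi$ satisfy
\begin{equation}\label{goal}
\langle\Op(V)\psi,\psi\rangle\ge w-o(1).
\end{equation}
Then each of their quantum limits has $\int V_k\,d\mu\ge w$ for all $k$, and this gives \eqref{weight}. It remains to find such eigenvectors.

\step5 {\it Proof of (a).} The operator $\overline V$ commutes with $U_0$. So its top eigenspace contains a unit eigenvector $\psi$ of $U_0$. For this vector $\langle\Op(V)\psi,\psi\rangle=\langle\overline V\psi,\psi\rangle$, and \eqref{goal} follows from \eqref{top}.

\step6 {\it Proof of (b).} Let $\eps=e^{-1/\hbar}$ and $H=\eps\hbar V/2\pi$. Then $H=O(\hbar^\infty)$ in $C^\infty(\T)$, and $U=U_0e^{i\eps\Op(V)}$. Multiply $U_0$ by a scalar so that $U_0^P=1$. Expanding the product $U^P$ gives
\[
U^P=1+i\eps P\,\overline V+O(\eps^2P^2).
\]
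Hence the self-adjoint operator
\[
\Xi=\frac{U^P-U^{-P}}{2i\eps P}
\]
equals $\overline V+O(\eps P)$. It is a function of $U$, so every eigenbasis of $U$ contains a top eigenvector $\psi$ of $\Xi$. Since $\|U^t-U_0^t\|\le2\eps P$ for $0\le t\le P$, we obtain
\[
\langle\Op(V)\psi,\psi\rangle=\langle\overline V\psi,\psi\rangle+O(\eps P)=\max\operatorname{spec}\overline V+O(\eps P).
\]
As $\eps P\to0$, this gives \eqref{goal}. Theorem \ref{scars} is proved. $\hfill\blacksquare$

\subsection{Optimality of the constant}
Fix $n\ge2$. By Hilbert's irreducibility theorem there is a symmetric integral $n\times n$ matrix $C$ with irreducible characteristic polynomial. Its eigenvalues $\tau_1>\dots>\tau_n$ are real. The matrices
\[
A_k=\begin{pmatrix}kI+C&-I\\ I&0\end{pmatrix}\in Sp(2n,\Z)
\]
have characteristic polynomial $\prod_i\big(x^2-(k+\tau_i)x+1\big)$. By the same theorem, the first factor is irreducible over $\Q(\tau_1)$ for infinitely many positive integers $k$. For these $k$ the whole polynomial is irreducible over $\Q$.

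When such a $k$ is large, $A_k$ is hyperbolic and dominated, and $\chi_i=\log k+o(1)$ for every $i$. By Theorem \ref{scars} it has a quantum limit that gives mass at least $\frac12-o(1)$ to a finite set. So no constant larger than $\frac12$ can appear in \eqref{main}. This completes the proof of Theorem \ref{half}. $\hfill\blacksquare$

\end{document}
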